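\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{THEOREM}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Finitely many families of prescribed genus]{Embedded minimal surfaces of prescribed genus form finitely many families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53A10; Secondary: 49Q05, 53C42}

\begin{abstract}
We prove that, for each $g$, the complete embedded minimal surfaces in $\RR^3$ of genus $g$ and finite topology belong to finitely many deformation families. The main work concerns surfaces with one end. Without assuming any symmetry, we bound the curvature of a genus-$g$ helicoid, and the distance from its handles to its axis, in terms of its genus and pitch. We also show that the space of genus-$g$ helicoids that contain their axis is compact.
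\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ends of complete embedded minimal surfaces of finite topology in $\RR^3$ are now well understood. Colding and Minicozzi \cite{CM} proved that every such surface is proper. If it has at least two ends, then it has finite total curvature by Collin's theorem \cite{Co}, and Meeks, P\'erez and Ros \cite{MPR} bounded the number of ends in terms of the genus. If it has one end and is not a plane, then it is asymptotic to a helicoid \cite{MR,BB1,MP}, and it is called a \emph{genus-$g$ helicoid}. Weber, Hoffman and Wolf \cite{WHW} constructed a genus-one helicoid, and Hoffman, Traizet and White \cite{HTW1,HTW2,HTW} constructed one of every genus.

Much less is known about how many surfaces there are of each type. Meeks and Rosenberg conjectured that the genus-$g$ helicoid is unique (see \cite[Conjecture 1.2]{MPR}), but for $g\ge2$ we know of no published bound on the size of the moduli space.

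In this paper we prove that in each genus there are only finitely many deformation families of complete embedded minimal surfaces of finite topology. In particular, only finitely many genus-$g$ helicoids are rigid.

For surfaces with several ends, the Weierstrass data are algebraic, and finiteness follows from \cite{MPR} and a general tameness property of periods. For helicoids the Gauss map has an essential singularity, so the periods are oscillatory integrals and that argument fails. We instead determine how a sequence of genus-$g$ helicoids of fixed pitch can degenerate. The only possibility is that it splits along its axis into helicoids of lower genus and of the same pitch. Near such a splitting, the period equations are real analytic in the reciprocals of the distances between the pieces, and this gives finiteness.

The closest earlier work is by Bernstein and Breiner. Using Colding--Minicozzi lamination theory, they proved that the space of genus-one helicoids is compact \cite{BB2}. In higher genus they showed that the handles of a degenerating sequence gather in clusters, each of which converges at its own scale to a helicoid of lower genus \cite{BB3}. They left open whether genus can actually be lost in this way. Our description sharpens theirs by tying every scale to the pitch and by controlling the whole surface, and its proof is independent of \cite{BB2,BB3}. We also prove that no genus is lost if the surfaces contain their axis. For symmetric surfaces of genus one, this is due to Hoffman and White \cite{HW}.

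Several of our tools come from elsewhere. The idea of excluding small distant necks by a balance of forces is from \cite{Tr} and \cite{HTW2}. In \cite{HTW2} the necks are catenoids arranged on a line. Here they can be arbitrary surfaces of finite total curvature in arbitrary positions, so we use a single dilation identity for all of them together. The decomposition into such pieces follows \cite{Ros,Wh}. The barrier in section~\ref{sec:locate} is from \cite{CKMR}. The gluing of differentials in section~\ref{sec:one-end} is the method of \cite{Fay,GKN}, and the use of o-minimality for periods is as in \cite{BBKT}.

Our results do not decide the uniqueness conjecture. They also do not show that the number of genus-$g$ helicoids is finite, because we cannot exclude a family of positive dimension. We do not know whether splitting occurs for surfaces without symmetry.

Section~\ref{sec:data} collects background, and section~\ref{sec:main} states the theorems. Sections~\ref{sec:f}--\ref{sec:proof2} analyze degenerating sequences. Section~\ref{sec:symmetric} treats symmetric helicoids. Sections~\ref{sec:one-end} and~\ref{sec:more-ends} prove finiteness.

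\section{Genus-$g$ helicoids and their Weierstrass data}\label{sec:data}

\subsection*{Notation}
We write points of $\RR^3$ as $(\zeta,x_3)\in\CC\times\RR$, and we let $Z$ be the vertical line $\zeta=0$. A minimal surface with Gauss map $G$ and height differential $dh$ is given by
\begin{equation}\label{eq:W}
d\zeta=\tfrac12\big(\overline{G^{-1}dh}-G\,dh\big),\qquad dx_3=\Re dh .
\end{equation}
The data define an immersion precisely when the zeros of $dh$ are the zeros and poles of $G$, with the same multiplicities, and
\begin{equation}\label{eq:periods}
\oint G^{-1}dh=\overline{\oint G\,dh},\qquad \Re\oint dh=0
\end{equation}
for every closed curve. The data $(e^{iw},dw)$, where $w=t+is$, give the helicoid
\[
H=\{(-ie^{it}\sinh s,\ t)\}.
\]
It is invariant under the screw motions $\sigma_q(\zeta,x_3)=(e^{iq}\zeta,x_3+q)$.

\begin{theorem}[\cite{BB1}, {\cite[Theorem 1.1]{MP}}]\label{thm:end}
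A genus-$g$ helicoid is conformally a compact Riemann surface $\Sigma$ minus a point $p$. After a similarity of $\RR^3$, the forms $dh$ and $dG/G$ are meromorphic on $\Sigma$, and the end has a conformal coordinate $w$, $|w|\ge R$, in which $G=e^{iw}$ and $dh=(1+O(w^{-2}))\,dw$.
\end{theorem}

\subsection*{The function $f$}
On all of $\Sigma$ we set
\[
dw=\frac{dG}{iG},\qquad s=-\log|G|,\qquad \theta=\arg G,\qquad f=\frac{dh}{dw}.
\]
Thus $w=\theta+is$ locally. Primes denote derivatives with respect to $w$. The form $dh$ has $2g$ zeros. The form $dw$ has a double pole at $p$ and simple poles at the zeros of $dh$, so it has at most $4g$ zeros. Hence, for $g\ge1$, $f$ is a nonconstant meromorphic function of degree at most $4g$. It equals $1$ at $p$, $0$ at the other poles of $dw$, and $\infty$ at the zeros of $dw$.

\subsection*{Far from the handles}

\begin{lemma}\label{lem:far}
Let $q_1,\dots,q_m$ be real, and let $f=1+\sum f_j$, where $f_j$ is holomorphic on $|w-q_j|\ge R$ and
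\[
|f_j|\le C|w-q_j|^{-2},\qquad \oint f_je^{\pm iw}dw=0 .
\]
Let $d=\min|w-q_j|$. After a translation, the surface with data $(e^{iw},f\,dw)$ satisfies
\begin{equation}\label{eq:far}
x_3=t+O(d^{-1}),\qquad \zeta=-ie^{it}\sinh s+O(d^{-2}\cosh s),
\end{equation}
and it is embedded on a set $\{d\ge R'\}$. The constants and $R'$ depend only on $m$, $R$ and $C$.
\end{lemma}

\begin{proof}
The estimate for $x_3$ is clear. Set
\[
P_j(w)=e^{iw}\int_{-i\infty}^w f_je^{-i\omega}d\omega,\qquad
Q_j(w)=e^{-iw}\int_{+i\infty}^w f_je^{i\omega}d\omega .
\]
These functions are single-valued by hypothesis. Integrate along vertical rays, with a detour around the disk if necessary. Since $|f_j(\omega)|\le C|w-q_j|^{-2}(1+|\omega-w|)^2$, both functions are $O(|w-q_j|^{-2})$. By \eqref{eq:W},
\begin{equation}\label{eq:PQ}
\zeta=\tfrac12(\overline P-Q),\qquad P=e^{-iw}\Big(i+\sum P_j\Big),\qquad Q=e^{iw}\Big(-i+\sum Q_j\Big),
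\end{equation}
which gives \eqref{eq:far}.

By \eqref{eq:far}, two points of $\{d\ge R'\}$ with the same image are at distance $O(1/R')$. The immersion is injective on such small disks because $f$ is close to $1$.
\end{proof}

The lemma applies, with $m=1$, to the end in theorem~\ref{thm:end}. A genus-$g$ helicoid is \emph{normalized} if its data are as in that theorem and \eqref{eq:far} holds with no translation. Every genus-$g$ helicoid is similar to a normalized one.

\subsection*{Three quoted results}

\emph{White's compactness theorem} \cite[\S2]{Wh}. Let $Y_n$ be properly embedded minimal surfaces in an open subset of $\RR^3$, with locally bounded area and genus. A subsequence converges to a smooth, properly embedded minimal surface $Y$, and the convergence is smooth on every component of multiplicity one. Suppose $y_n\in Y_n$ converges to $y\in Y$ and $\lambda_n\to\infty$. Then a subsequence of $\lambda_n(Y_n-y_n)$ converges either to a union of parallel planes or, smoothly and with multiplicity one, to a nonflat properly embedded surface of finite total curvature whose ends are parallel to the tangent plane of $Y$ at $y$.

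\emph{The halfspace theorem} \cite{HM}. A nonflat, properly embedded minimal surface in $\RR^3$ does not lie in a halfspace.

\emph{Montel's theorem} (see \cite{Sch}). Holomorphic functions that omit $0$ and take the value $1$ a bounded number of times form a normal family. Consequently, if $k_n$ are zero-free holomorphic functions of bounded valence on a domain containing $y_0$, then a subsequence of $k_n/|k_n(y_0)|$ converges to a zero-free holomorphic function.

\section{The Main Theorems}\label{sec:main}

By a \emph{deformation} we mean a path of complete embedded minimal surfaces of finite topology along which the compact Riemann surface, the punctures and the Weierstrass data vary continuously. Two surfaces are in the same \emph{family} if a deformation joins them.

\begin{THEOREM}\label{thm1}
For each $g\ge0$, the complete embedded minimal surfaces in $\RR^3$ with genus $g$ and finite topology form finitely many families.
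\end{THEOREM}

\begin{corollary}\label{cor:dichotomy}
Either there are finitely many genus-$g$ helicoids up to similarity, or there is a real analytic one-parameter family of them that is not constant up to similarity.
\end{corollary}

Theorem~\ref{thm1} is proved in sections~\ref{sec:one-end} and~\ref{sec:more-ends}. For one end, it rests on the following theorem.

\begin{THEOREM}\label{thm2}
Let $M_n$ be normalized genus-$g$ helicoids, $g\ge1$. After passing to a subsequence, there are real numbers $q_1<\dots<q_m$ depending on $n$, with $q_{j+1}-q_j\to\infty$, and normalized helicoids $L_1,\dots,L_m$, with the following properties:
\begin{enumerate}
\item The genera of the $L_j$ are positive and their sum is $g$.
\item $\sigma_{-q_j}M_n$ converges to $L_j$ smoothly on compact sets, with multiplicity one.
\item There are $R$ and $C$, independent of $n$, such that $M_n$ is the union of a surface as in lemma~\ref{lem:far}, parametrized by $\{d\ge R\}$, and $m$ compact pieces. The $j$th piece is bounded by the circle $|w-q_j|=R$. Its image under $\sigma_{-q_j}$ converges to the compact part of $L_j$ bounded by $|w|=R$.
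\end{enumerate}
\end{THEOREM}

Arguing by contradiction, one immediately obtains:

\begin{corollary}
There is a constant $C(g)$ such that every normalized genus-$g$ helicoid has curvature at most $C(g)$ and consists of two multigraphs outside the cylinder $|\zeta|\le C(g)$.
\end{corollary}

Following \cite{HTW1}, we call a surface a \emph{$Y$-surface} if a $180^\circ$ rotation of $\RR^3$ preserves the surface and its orientation and acts on its first homology by $-1$. The helicoids constructed in \cite{HTW} are $Y$-surfaces and contain $Z$. Either property alone prevents splitting.

\begin{THEOREM}\label{thm3}
For each $g$, the space of normalized genus-$g$ helicoids that contain $Z$ is compact modulo the screw motions $\sigma_q$. So is the space of those that are $Y$-surfaces.
\end{THEOREM}

\section{The helicoidal part of the surface}\label{sec:f}

From here through section~\ref{sec:proof2}, $M=M_n$ is a sequence of normalized helicoids of genus $g\ge1$. We pass to subsequences without comment and usually omit the index $n$. All assertions are for large $n$, and $C$ denotes constants independent of $n$.

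We may assume that the critical values of $f$ converge. Let $E$ be the finite set consisting of their limits together with $0$, $1$ and $\infty$. Embeddedness enters first in the following lemma.

\begin{lemma}\label{lem:bounded}
Over each compact set disjoint from $E$, the function $k=dw/df$ is bounded independently of $n$.
\end{lemma}

\begin{proof}
The meromorphic function $k$ has at most $12g$ poles. Let $V$ be a simply connected domain whose closure is disjoint from $E$. On each branch of $f^{-1}$ over $V$, $k$ is a zero-free holomorphic function of $y=f$, of bounded valence.

Suppose the lemma fails. We can choose $V$ to contain a point $i\tau$ with $\tau$ real and nonzero. By Montel's theorem, we can choose a branch on which $k/\lambda_n$ converges to a zero-free function, where $\lambda_n\to\infty$. Then $w$ is univalent on a fixed disk about $i\tau$. For $y$ near $i\tau$, the image contains a disk about $w(y)$ of radius comparable to $\lambda_n$, and $f-y\to0$ uniformly at bounded distance from $w(y)$.

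\emph{Case 1: $|s(i\tau)|/\lambda_n$ is bounded away from $0$.} Then $|s|\to\infty$ uniformly on a short horizontal segment $I$ centered at $i\tau$. We treat $s\to+\infty$; in the other case the two terms in \eqref{eq:W} exchange roles. For $y\in I$, $w_0=w(y)$ and $|\xi|\le10$,
\[
2\,\overline{G(w_0)}\,\big(\zeta(w_0+\xi)-\zeta(w_0)\big)\longrightarrow\overline{iy\,(e^{-i\xi}-1)}
\]
in $C^1$, uniformly in $y$. The limit has a nondegenerate zero at $\xi=2\pi$. Hence there is $\xi(y)=2\pi+o(1)$, continuous in $y$, such that $\zeta(w_0+\xi(y))=\zeta(w_0)$. The heights of these two points differ by $2\pi\Re y+o(1)$, which changes sign on $I$. Thus $M$ intersects itself, a contradiction.

\emph{Case 2: $s(i\tau)/\lambda_n\to0$.} Then $s$ vanishes at points $y_n\to i\tau$. Centered at $w(y_n)$, the immersions converge, after rigid motions, to the immersion of $\CC$ with data $(e^{iw},i\tau\,dw)$. This is the universal covering of a catenoid.

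Since $M$ is embedded, the sheet parametrized by $w+2\pi$ is the normal graph of a nowhere vanishing function over the sheet parametrized by $w$. By the Harnack inequality, these functions converge after normalization to a positive solution of $\Delta v+2v/\cosh^2s=0$ on $\CC$. No such solution exists, because $-\partial_s^2-2/\cosh^2s$ has the negative eigenvalue $-1$.
\end{proof}

Both $x_3$ and $s$ are single-valued, so we can use
\[
\Psi=x_3+is
\]
as a chart. Note that $d\Psi=dw+\Re((f-1)\,dw)$.

\begin{proposition}\label{prop:plane}
There are a constant $R_0$ and a bounded number of points $q_j\in\CC$, called \emph{centers}, with the following properties:
\begin{enumerate}
\item The distances between centers tend to $\infty$. The set of centers is invariant under complex conjugation. Each center is either real or satisfies $|\Im q_j|\to\infty$.
\item Let $d$ denote the distance from $\Psi$ to the centers. A domain in $M$ containing the end is mapped by $\Psi$ diffeomorphically onto $\{d\ge R_0\}$. On that domain $|f-1|<1/100$.
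\item On that domain, $f\to1$ as $d\to\infty$, uniformly for large $n$. Moreover $|f'|\le C/d$ and $|f''|\le C/d^2$ where $d\ge2R_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\eps<1/100$ less than the distance from $1$ to the rest of $E$. For $0<\eps'\le\eps$, let $U(\eps')$ be the component of $\{|f-1|<\eps'\}$ containing $p$. By lemma~\ref{lem:bounded}, $\Psi(\partial U(\eps'))$ consists of at most $4g$ closed curves of bounded length.

On $U(\eps')\setminus\{p\}$, the map $\Psi$ is a local diffeomorphism, and its number of preimages is locally constant off those curves. Near infinity the number is one. Hence $\Psi$ is a diffeomorphism over the unbounded component of the complement of the curves.

Take $\eps'=\eps$. Choose a point on each curve, add the conjugates of these points, and merge points that stay a bounded distance apart. This gives centers satisfying (1) and (2).

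Now fix $\eps'<\eps$, and suppose that the distance from one of the curves $\Psi(\partial U(\eps'))$ to the centers tends to $\infty$. That curve is enclosed by a circle of bounded radius on which $|f-1|<\eps'$. By the maximum principle $|f-1|<\eps'$ on the curve, which is false. So all these curves stay near the centers, and $|f-1|<\eps'$ wherever $d$ is sufficiently large. The remaining bounds are Cauchy estimates.
\end{proof}

From now on, sets such as $\{d\ge R\}$ refer to this domain. Define $c$ on it by
\begin{equation}\label{eq:c}
\zeta=\tfrac12\Big(\overline{G^{-1}(if+f')}-G\,(-if+f')\Big)+c .
\end{equation}

\begin{lemma}\label{lem:c}
At a point where $d\ge4R_0$,
\[
|c|\le C+C\cosh s\,\big(e^{-d/2}+\sup|f''|\big),
\]
the supremum being over the disk of radius $d/2$ about the point.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:c} and using \eqref{eq:W} gives $|dc|\le\cosh s\,|f''|\,|dw|$. Since $M$ is normalized, $c\to0$ at the upper end of the line $s=2R_0$. The integral of $|f''|$ along that line is bounded, so $|c|\le C$ on the line.

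Join the given point to the line by a path in the $s$-direction, with bounded detours around the centers. The first $d/2$ of its length contributes at most $C\cosh s\,\sup|f''|$. The rest contributes at most $C+Ce^{-d/2}\cosh s$.
\end{proof}

It follows that, as $d$ and $|s|$ both tend to $\infty$,
\begin{equation}\label{eq:sheets}
\begin{gathered}
\log\zeta=|s|-\log2+i(\theta\mp\pi/2)+o(1),\\
d\log\zeta=d|s|+i\,d\theta+o(|dw|),\qquad dx_3=d\theta+o(|dw|),
\end{gathered}
\end{equation}
with the upper sign for $s>0$. Thus, in that range, $M$ consists of two nearly horizontal multigraphs, each rising by about $2\pi$ per turn.

Fix $R$ so large that these errors are less than $1/100$ when $d\ge R/2$ and $|s|\ge R/2$. Let $\Omega=\{d\ge R\}$, let $\gamma_j$ be its boundary loop around $q_j$, and let $K$ be the closure of $M\setminus\Omega$.

\section{Locating the handles}\label{sec:locate}

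\begin{proposition}\label{prop:confine}
The compact surface $K$ is a disjoint union of pieces $K_j$ of two kinds:
\begin{enumerate}
\item For each real center $q_j$, there is a \emph{central} piece. It is bounded by $\gamma_j$ and lies within distance $C$ of the point $(0,q_j)$.
\item For each center with $\ell_j:=\Im q_j>0$, there is a \emph{remote} piece. It is bounded by the loops around $q_j$ and $\overline{q_j}$ and lies in the region
\[
|x_3-\Re q_j|\le C,\qquad \big|\log|\zeta|-\ell_j\big|\le C .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $R_1$ much larger than $R$, and let $\mathcal G=\{s\ge R_1,\ d\ge R_1\}$. This set is connected. For $x\in\mathcal G$, let $r=|\zeta(x)|$. By \eqref{eq:sheets}, the sheet through $x$ and the next sheet of the same multigraph are graphs over the disk $|\zeta-\zeta(x)|\le r/2$. Let $W(x)$ be the closed region between them. Its height is at most $10$.

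Since $M$ is embedded, $K$ misses the two graphs. Since the set of centers is invariant under conjugation, $\partial K$ misses $W(x)$.

Call $x$ \emph{clear} if $K\cap W(x)$ has no points with $|\zeta-\zeta(x)|\le r/10$. On any minimal surface,
\[
\Delta\log|\zeta-\zeta(x)|\le\frac{|\nabla x_3|^2}{|\zeta-\zeta(x)|^2},\qquad \Delta x_3^2=2|\nabla x_3|^2 .
\]
So if $x$ is clear, the function
\[
\log|\zeta-\zeta(x)|-100\,r^{-2}(x_3-x_3(x))^2
\]
is superharmonic on $K\cap W(x)$. Its minimum is attained where $|\zeta-\zeta(x)|=r/2$. As $r$ is large, $|\zeta-\zeta(x)|>r/4$ throughout $K\cap W(x)$. Therefore every point of $\mathcal G$ on the same sheet within horizontal distance $r/10$ of $x$ is clear.

Points with very large $s$ are clear because $K$ is compact. Hence every point of $\mathcal G$ is clear.

By \eqref{eq:sheets}, any point of $\RR^3$ outside the cylinder $|\zeta|\le C$ and outside the regions in (2) lies in $W(x)$ for some $x\in\mathcal G$ directly below it. So $K$ is contained in the union of the cylinder and those regions, and these sets are pairwise disjoint.

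The part of $K$ in the cylinder is bounded by the loops around the real centers. If $t_0$ is farther than a suitable constant from all the real centers, the subharmonic function $|\zeta|^2-(x_3-t_0)^2$ is negative on those loops. Hence that part of $K$ has no points at height $t_0$. This proves (1).
\end{proof}

\begin{lemma}\label{lem:central}
Let $K_j$ be a central piece. Then $M-(0,q_j)$ converges smoothly, with multiplicity one, to a helicoid whose genus is that of $K_j$. Moreover $\oint_{\gamma_j}dw=0$.
\end{lemma}

\begin{proof}
The piece $K_j$ has bounded diameter and bounded boundary length, hence bounded area. By \eqref{eq:c}, the part of $\Omega$ in a fixed ball about $(0,q_j)$ has bounded image under $\Psi-q_j$, so it also has bounded area. White's theorem gives a limit $L$.

Outside a compact set, $L$ is the limit of $\Omega$ and is therefore the image of an annulus. In particular $L$ is connected, since it has no compact components. Near the axis, at a large fixed height above $q_j$, the surface $M$ is close to a single helicoid with vertical axis. So the multiplicity is one and the convergence is smooth.

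Thus $L$ has one end, has the genus of $K_j$, and is asymptotic to a helicoid with vertical axis. By theorem~\ref{thm:end}, its Gauss map has winding number zero around the end. This is the last assertion.
\end{proof}

\section{The remote pieces}\label{sec:remote}

In this section $K_j$ is a remote piece, $\ell=\ell_j$ and $r=e^{\ell}$.

\begin{proposition}\label{prop:bubbles}
There is a finite, possibly empty, collection of points $y_i\in K_j$ and scales $\rho_i\to0$ with the following properties:
\begin{enumerate}
\item $(M-y_i)/\rho_i$ converges smoothly to a nonflat embedded minimal surface $T_i$ of finite total curvature with horizontal ends.
\item Fix a large $\Lambda$, and let the \emph{bubble} $B_i$ be the part of $M$ corresponding to $T_i\cap\{|\zeta|\le\Lambda\}$. The bubbles are disjoint subsets of $K_j$. On the rest of $K_j$, the slope is at most $C/\Lambda$.
\item Remove the bubbles and fill in each of their boundary circles with a graphical disk. Then $K_j$ becomes two graphs over Jordan domains in the $\log\zeta$-plane, one bounded by each loop of $\partial K_j$.
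\item $\oint dw=0$ on both loops of $\partial K_j$.
\end{enumerate}
\end{proposition}

Here and below, constants do not depend on $\Lambda$, but $n$ is taken large depending on $\Lambda$.

\begin{proof}
On one loop of $\partial K_j$ we have $G\to0$, and on the other $G\to\infty$. The winding numbers are bounded, and $G$ has at most $2g$ zeros. So $G$ takes each value of modulus $1$ a bounded number of times on $K_j$. Choose such a value $G_0$ that is not a limit of critical values of $G$. Let the $y_i$ be its preimages in $K_j$, and let $\rho_i=|f(y_i)|$.

Near $y_i$, over a fixed disk about $G_0$, $f$ is a zero-free holomorphic function of $G$ of bounded valence. By Montel's theorem $f/\rho_i$ converges. So this part of $(M-y_i)/\rho_i$ converges to a nonflat minimal disk. Since $K_j$ has bounded height, $\rho_i$ is bounded.

Choose two sheets of $\Omega$ over the disk $|\zeta-\zeta(y_i)|\le|\zeta(y_i)|/2$, one above $K_j$ and one below it, at bounded vertical distance. Let $Y$ be the part of $M$ between them. The diameter and boundary length of $K_j$ are $O(r)$, so $Y$ has area $O(r^2)$. Near the origin, $(Y-y_i)/r$ converges to a horizontal disk.

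White's theorem now shows that $(Y-y_i)/\rho_i$ converges to a surface $T_i$ as in (1). By the halfspace theorem $T_i$ does not lie in a slab, so $\rho_i\to0$. This proves (1).

If $|y_k-y_i|=O(\rho_i)$, then $y_k$ converges to a point of $T_i$ at which the Gauss map is unbranched, so $\rho_k$ is comparable to $\rho_i$. Keep one point from each such group. The bubbles are then disjoint. They do not meet $\partial K_j$, since otherwise $T_i$ would contain an open piece of a plane.

On the closure $K'$ of $K_j\setminus\bigcup B_i$, the function $G$ omits $G_0$. On $\partial K'$, either $|G|$ or $1/|G|$ is at most $C/\Lambda$. By the argument principle, $G$ omits the whole annulus $C/\Lambda<|G|<\Lambda/C$ on $K'$. This proves (2).

Each boundary circle of $B_i$ is a graph over a round circle of radius $\Lambda\rho_i$. Extend $K'$ smoothly across it by the graph of a function $u$ with
\begin{equation}\label{eq:cap}
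|\nabla u|\le C/\Lambda,\qquad |\nabla^2u|\le C/(\Lambda^2\rho_i).
\end{equation}
These caps need not be minimal or disjoint from one another in $\RR^3$. The resulting compact surface projects to $\CC\setminus\{0\}$ by a local diffeomorphism, so each of its components has boundary. The normal points up along one loop and down along the other. Hence there are exactly two components, one for each loop.

By Stokes' theorem, $\oint d\zeta/\zeta=0$ on each loop. With \eqref{eq:sheets}, this proves (4). It also shows that $\log\zeta$ maps each loop to a curve $C^1$-close to a round circle, with $\Omega$ on the outside. By the Gauss--Bonnet theorem for the flat metric $|d\zeta/\zeta|$, each component is a disk. By the argument principle, $\log\zeta$ is injective on it. This proves (3).
\end{proof}

Let $\delta_j$ be the largest of the $\rho_i$, with $\delta_j=0$ if there are no bubbles. For any fixed $R'\ge R$, we may enlarge the two graphs by adding the annuli $R\le d\le R'$.

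\begin{lemma}\label{lem:potential}
Let $u$ be the height function of one of these graphs, and let $\phi=u-\arg\zeta$.
\begin{enumerate}
\item The maximum and minimum of $\phi$ differ from its maximum and minimum on the boundary by at most $C\delta_j(\ell+|\log\delta_j|)$.
\item $\displaystyle\int|\nabla u|^4\le C(\delta_j^2\Lambda^{-2}+r^{-2})$, where the gradient and the integral are taken in the $\zeta$-plane.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\arg\zeta$ solves the minimal surface equation, and so does $u$ outside the caps. Subtract the two equations and use the coordinate $z=\log\zeta$, whose range has bounded diameter. We get
\[
\Div(A\nabla\phi)=\sum F_i,
\]
where $A$ is symmetric and $|A-I|\le C/\Lambda^2$. By \eqref{eq:cap}, $F_i$ is supported in disks of radius comparable to $\Lambda\rho_i/r$, and $|F_i|\le Cr^2/(\Lambda^2\rho_i)$.

The Green's function is at most $C\log(C/|z-z'|)$ by \cite{LSW}. So $F_i$ contributes at most $C\rho_i\log(r/\rho_i)$ to $\phi$, and (1) follows from the maximum principle.

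For (2), let $\chi$ be a cutoff function that passes from $1$ to $0$ in an annulus of $\Omega$ surrounding the graph. On that annulus, $\nabla\phi$ is bounded, and we subtract a constant so that $\phi$ is bounded too. Then
\[
\Delta(\chi\phi)=\sum F_i+\Div\big((I-A)\nabla(\chi\phi)\big)+\Div(\phi A\nabla\chi)+\langle A\nabla\phi,\nabla\chi\rangle .
\]
The Calder\'on--Zygmund and Sobolev inequalities give
\[
\|\nabla(\chi\phi)\|_4\le C\sum\|F_i\|_{4/3}+C\Lambda^{-2}\|\nabla(\chi\phi)\|_4+C .
\]
Since $\|F_i\|_{4/3}\le C(r\rho_i/\Lambda)^{1/2}$, we obtain $\int|\nabla_z u|^4\le C(r^2\delta_j^2\Lambda^{-2}+1)$. Returning to the $\zeta$-plane multiplies the integral by a factor comparable to $r^{-2}$.
\end{proof}

\section{Handles cannot drift away from the axis}\label{sec:drift}

\begin{proposition}\label{prop:nodrift}
No remote piece contains a bubble.
\end{proposition}

The idea is as follows. A bubble at distance $e^\ell$ from the axis has to close a gap of size about $\pi$, so its size $\delta$ is at least of order $1/\ell$. In the first variation formula for horizontal dilations, bubbles contribute a negative term of order $\delta^2$. The surrounding surface can supply only $O(\delta^2/\ell)$.

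We suppose that some remote piece contains a bubble, and we set
\[
\kappa=\max_j\delta_j\ell_j .
\]

By lemma~\ref{lem:central} and proposition~\ref{prop:bubbles}, $w$ is single-valued on $\Omega$. The map $w-\Psi$ has small Lipschitz constant, so $w$ is injective on $\Omega$ and distorts distances by a bounded factor. Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
f=1+\sum f_j,\qquad f_j=\frac{\mu_j}{w-w_j}+O(|w-w_j|^{-2})
\end{equation}
for $d\ge 2R$. Here there is one term for each center, $f_j$ is holomorphic outside $w(\gamma_j)$, $w_j$ is a point of $w(\gamma_j)$, and $\mu_j=\frac1{2\pi i}\oint_{\gamma_j}dh$ is real.

For a real center, $\mu_j=0$ because $\gamma_j$ bounds $K_j$. The two loops of a remote piece have opposite values of $\mu$. These values are sums of vertical fluxes through ends of bubbles, so they are $O(\delta_j)$. The two loops are at distance $O(\ell_j)$ in the $w$-plane. Combining the terms of \eqref{eq:cauchy} in pairs, we get
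\begin{equation}\label{eq:dipole}
|f-1|\le\frac{C(1+\kappa)}{d^2},\qquad
|x_3-\Re w|\le\frac Cd+C\sum_j\delta_j\log\ell_j .
\end{equation}

\begin{lemma}\label{lem:kappa}
$\kappa$ is bounded away from $0$.
\end{lemma}

\begin{proof}
Suppose $\kappa\to0$, and consider a remote piece that contains a bubble. Choose $R'$ large. By \eqref{eq:dipole} and \eqref{eq:sheets}, on the two loops $d=R'$ around the piece, $x_3-\arg\zeta$ is within $1/10$ of $\pi/2$ and of $-\pi/2$, respectively. By lemma~\ref{lem:potential}(1), the same holds, up to $o(1)$, on the whole of the two graphs.

Consecutive ends of $T_i$ have opposite normals, so a bubble has boundary circles on both graphs. These circles project to the same circle in the $\zeta$-plane, and their heights differ by $o(1)$. This contradicts the fact that $\pi/2$ and $-\pi/2$ differ by $\pi$ modulo $2\pi$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:nodrift}]
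Choose a remote piece with $\delta_j\ell_j=\kappa$, and write $\delta=\delta_j$ and $\ell=\ell_j$. Since the number of centers is bounded, there is a square in the $\Psi$-plane, centered at $q_j$, with side between $\ell/2$ and $\ell$, whose boundary is at distance at least $\beta\ell$ from all the centers. Here $\beta>0$ does not depend on $n$.

Let $\Gamma_+$ and $\Gamma_-$ be the curves in $\Omega$ over the boundaries of this square and of its conjugate. They bound a compact part of $M$. Let $S$ be that part with all its bubbles removed. Every remote piece $K_k$ in it has $\ell_k\ge\ell/2$, and hence $\delta_k\le2\delta$.

For a curve $\gamma$ along which the surface is not vertical, set
\[
I(\gamma)=\int_\gamma\langle\zeta,\nu\rangle\,dl-\int_\gamma\langle\zeta,\nu_0\rangle\,dl_0 .
\]
Here $\nu$ is the conormal and $dl$ is arclength, while $\nu_0$ and $dl_0$ are the corresponding normal and arclength of the horizontal projection of $\gamma$. The divergence of the horizontal position vector on $M$ is $1+N_3^2$, where $N$ is the unit normal. Its divergence in the plane is $2$. Since $S$ is nowhere vertical, the divergence theorem gives
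\begin{equation}\label{eq:pohozaev}
I(\Gamma_+)+I(\Gamma_-)=\sum_iI(\partial B_i)+\int_S(1-|N_3|)^2\,dA,
\end{equation}
where the conormal on $\partial B_i$ points out of $B_i$. We estimate the three terms.

\emph{The bubbles.} The total flux across $\partial B_i$ is zero, so $I(\partial B_i)$ is unchanged by translations. For a graph $u$ over a circle of radius $\Lambda$ centered at the origin,
\[
I=\Lambda^2\int_0^{2\pi}\Big(\frac{1+u_T^2}{\sqrt{1+|\nabla u|^2}}-1\Big)\,d\vartheta,
\]
where $u_T$ is the tangential derivative. For an end $u=\alpha\log|\zeta|+\text{const}+O(1/|\zeta|)$, this equals $-\pi\alpha^2+O(1/\Lambda)$. Therefore
\[
I(\partial B_i)=\rho_i^2\Big(-\pi\sum\alpha^2+O(1/\Lambda)+o(1)\Big),
\]
the sum being over the ends of $T_i$. That sum is positive by the halfspace theorem. So there is $c_0>0$ such that $\sum_iI(\partial B_i)\le-c_0\delta^2$ for all large $\Lambda$.

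\emph{The integral over $S$.} On a graph, $(1-|N_3|)^2dA$ is at most $|\nabla u|^4$ times the area element of the plane. On $S\cap\Omega$ it equals $e^{-2|s|}|dh|^2$, and $|s|\ge\ell/2$. By lemma~\ref{lem:potential}(2), the integral is at most
\[
C\delta^2\Lambda^{-2}+C\ell^2e^{-\ell}.
\]

\emph{The outer curves.} Orient $\Gamma_+$ as a boundary. The harmonic conjugate of $\zeta$ has differential $d\zeta^*=\frac i2(\overline{G^{-1}dh}+G\,dh)$. The two integrands in $I(\Gamma_+)$ are $\Re(\bar\zeta\,d\zeta^*)$ and $-\Im(\bar\zeta\,d\zeta)$, because the projection reverses orientation where $|G|<1$. Thus
\[
I(\Gamma_+)=-\Im\oint\bar\zeta\,G\,dh .
\]
By \eqref{eq:dipole} and lemma~\ref{lem:kappa}, $|f-1|\le C\kappa/d^2$, so $|f''|\le C\kappa/d^4$. On $\Gamma_+$ we have $d\ge\beta\ell$ and $s\ge\ell/2$. Hence \eqref{eq:c} and lemma~\ref{lem:c} give
\[
\bar\zeta\,G=\tfrac12(if+f')+O(\kappa\ell^{-4}).
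\]
The curve has length $O(\ell)$ in the $w$-plane, and $\oint ff'dw$, $\oint dw$ and $\Re\oint f\,dw$ all vanish. Therefore
\[
I(\Gamma_+)=-\tfrac12\Re\oint(f-1)^2dw+O(\kappa\ell^{-3})=O(\kappa^2\ell^{-3})=O(\delta^2/\ell).
\]
In the same way, $I(\Gamma_-)=\Im\oint\zeta\,G^{-1}dh=O(\delta^2/\ell)$.

By lemma~\ref{lem:kappa}, $\ell^2e^{-\ell}=o(\delta^2)$. Dividing \eqref{eq:pohozaev} by $\delta^2$ and letting $n\to\infty$, we get $0\le-c_0+C\Lambda^{-2}$. This is false for large $\Lambda$.
\end{proof}

\section{The proof of theorem~\ref{thm2}}\label{sec:proof2}

By propositions~\ref{prop:bubbles} and~\ref{prop:nodrift}, each remote piece is a pair of disks. A central piece of genus zero is also a disk.

On the boundary of such a disk, $dh$ and $dw$ are close to $d\Psi$. By the argument principle, $dh$ has no zeros in the disk. So $dw$ has no poles there, and then, by the argument principle again, no zeros. Hence $w$ extends injectively and $f$ extends holomorphically across the disk. The corresponding term $f_j$ in \eqref{eq:cauchy} vanishes, and we discard that center.

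The remaining centers are real, and their pieces have positive genera with sum $g$. The representation \eqref{eq:cauchy}, which did not use the existence of a bubble, holds with every $\mu_j=0$. It follows that $w-\Psi$ is bounded on $\Omega$. So, after enlarging $R$, we have $|f_j|\le C|w-q_j|^{-2}$ for $|w-q_j|\ge R$.

Each $\gamma_j$ bounds a compact part of $M$, so $\oint_{\gamma_j}G^{\pm1}dh=0$. This says that $\oint f_je^{\pm iw}dw=0$. Thus lemma~\ref{lem:far} applies, with no translation since $M$ is normalized.

By lemma~\ref{lem:central}, $\sigma_{-q_j}M$ converges to a helicoid $L_j$ with the genus of $K_j$. The estimates of lemma~\ref{lem:far} pass to the limit, so $L_j$ is normalized. \qed

\section{Symmetric helicoids: the proof of theorem~\ref{thm3}}\label{sec:symmetric}

We may assume $g\ge1$, and we must show that $m=1$ in theorem~\ref{thm2}.

Suppose first that the $M_n$ are $Y$-surfaces. The rotation preserves $H$ and its orientation, so its axis is horizontal. After a screw motion, the axis is at height $0$. A piece $K_j$ with $|q_j|\to\infty$ would be disjoint from its image, so it would embed in the quotient of $M_n$ by the rotation. That quotient has genus zero \cite[\S5]{HTW1}, whereas $K_j$ has positive genus. Hence $m=1$, and by smooth convergence the limit is a $Y$-surface.

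For surfaces that contain $Z$, we show that the pieces repel each other. For a normalized helicoid, write
\[
f=1+aw^{-2}+O(w^{-3})
\]
on the end.

\begin{lemma}\label{lem:a}
If a normalized helicoid $M$ of positive genus contains $Z$, then $a$ is real and positive.
\end{lemma}

\begin{proof}
Along $Z$, the normal and the conormal are horizontal, so $dh$ and $dw$ are real there. Hence $a$ is real.

Write $\zeta=re^{i\vartheta}$, and let $N_r,N_\vartheta,N_3$ be the cylindrical components of the normal. Set
\[
y(r)=\frac{\sqrt{1+r^2}\,\operatorname{arcsinh}r-r}{r^3},\qquad k(r)=r\,y(r),\qquad V=k\,\mathbf e_r+x_3\mathbf e_3 .
\]
One checks that $0<y<1$ and $k_r+y=(1-y)/(1+r^2)$, where $k_r=dk/dr$. In particular $k_r<1$. Also
\[
\Div_MV=(1-k_r)N_r^2+(1-y)\Big(|N_\vartheta|-\frac1{\sqrt{1+r^2}}\Big)^2+\frac{2(1-y)}{\sqrt{1+r^2}}\,|N_\vartheta| .
\]
On $H$, the first two terms vanish.

Note that $|N_\vartheta|\,dA=|dr\wedge dx_3|$. By Schwarz reflection, each regular level set of $x_3$ on $M$ is symmetric about $Z$. Its component through $Z$ is not a closed curve, since a reflection of a circle has two fixed points. So that component meets every cylinder about $Z$ at least twice, while a level set of $H$ meets it exactly twice. Hence
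\begin{equation}\label{eq:virial}
\int_{M\cap\{r\le r_1,\ |x_3|\le T\}}(1-k_r)N_r^2\,dA\le\Phi(M)-\Phi(H),
\end{equation}
where $\Phi$ is the flux of $V$ across the boundary of the indicated portion of the surface.

Fix a large $T$ and let $r_1\to\infty$. By \eqref{eq:PQ}, for $|s|\ge1$ we have
\[
x_3=t-\Re(a/w)+O(|w|^{-2}),\qquad \vartheta=t\mp\pi/2+O(|w|^{-2}),
\]
and the errors have derivatives $O(|w|^{-3}+e^{-2|s|}|w|^{-2})$. Furthermore, $r=|\sinh s|\,(1+O(|w|^{-2}))$, and the harmonic conjugate of $x_3$ is $s+O(|w|^{-1})$.

On $r=r_1$, each of the two boundary arcs turns through the angle $2T+O((\log r_1)^{-2})$, and $r_1k(r_1)=O(\log r_1)$. So these arcs contribute $o(1)$ to $\Phi(M)-\Phi(H)$. The same is true of the field $x_3\mathbf e_3$ on the top and bottom curves.

There remains the flux of $k\,\mathbf e_r$ across the top and bottom curves, which is zero for $H$. On each half of the top curve, oriented outward, this flux is $-\int kr|N_3|\,d\vartheta$. The part with $|s|\le1$ contributes $O(T^{-2})$. Elsewhere $kr|N_3|=|s|+O(1)$ and
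\[
\frac{d\vartheta}{ds}=-\frac{2aTs}{(T^2+s^2)^2}+O(|w|^{-3}+e^{-2|s|}|w|^{-2}).
\]
So the top curve contributes
\[
\int_{-\infty}^{\infty}\frac{2aTs^2}{(T^2+s^2)^2}\,ds+O(1/T)=\pi a+O(1/T).
\]
The bottom curve contributes the same amount.

Letting $T\to\infty$ in \eqref{eq:virial} gives $\int_M(1-k_r)N_r^2\,dA\le2\pi a$. The integral is positive, because otherwise $M$ would be ruled by horizontal lines through $Z$ and would have genus zero.
\end{proof}

Now suppose that the $M_n$ contain $Z$ and that $m\ge2$. Write
\[
f_j=a_j(w-q_j)^{-2}+O(|w-q_j|^{-3}).
\]
Each $L_j$ contains $Z$, so by lemma~\ref{lem:a} each $a_j$ converges to a positive number.

The torque about $Z$ across the loop $|w-q_m|=R$ vanishes, because the loop bounds. In the notation of \eqref{eq:PQ}, this torque is
\[
\Im\oint\bar\zeta\,d\zeta^*=\tfrac12\Re\oint P\,dQ
=\tfrac12\Re\oint\Big(i+\sum P_j\Big)\Big(1+\sum f_j\Big)\,dw .
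\]
Since $P_j'-iP_j=f_j$, we have $P_j=ia_j(w-q_j)^{-2}+O(|w-q_j|^{-3})$. Only the products $P_mf_k$ and $P_kf_m$ with $k<m$ contribute to the integral. Computing residues, we obtain
\[
\sum_{k<m}\Big(\frac{4\pi\Re(a_ma_k)}{(q_m-q_k)^3}+O\big((q_m-q_k)^{-4}\big)\Big)=0 .
\]
For large $n$, every term is positive. This contradiction proves theorem~\ref{thm3}. \qed

\section{Finiteness of families: theorem~\ref{thm1} for one end}\label{sec:one-end}

For $g=0$, the surface is a plane or a helicoid \cite{MR}. Let $g\ge1$. It suffices to consider normalized helicoids, since allowing mirror images at most doubles the number of families. By theorem~\ref{thm2}, both the one-ended case of theorem~\ref{thm1} and corollary~\ref{cor:dichotomy} follow from the next proposition.

\begin{proposition}
Let $M_n$ be a sequence with the properties listed in theorem~\ref{thm2}. Then infinitely many of the $M_n$ are joined to one another by piecewise real analytic deformations.
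\end{proposition}

\begin{proof}
We describe all the $M_n$ with large $n$ by finitely many parameters, subject to equations that remain analytic in the limit $n\to\infty$. Let $\Sigma_j$ be the compactification of $L_j$, with puncture $p_j$, Gauss map $G_j$ and genus $g_j$.

\emph{Step 1: the Gauss map.} The function $G_j$ has finitely many critical points, none in the end $|w|\ge R$. Near each one, $G_j$ is given by $\xi\mapsto\xi^e$ in suitable coordinates on $\Sigma_j$ and on the sphere. For small coefficients $\lambda_i$, cut out a disk about the critical point and glue in a disk on which the Gauss map is
\[
\Pi(\xi')=(\xi')^e+\lambda_{e-2}(\xi')^{e-2}+\dots+\lambda_0,
\]
using the identification $\xi=\Pi(\xi')^{1/e}$. Let $\lambda$ denote all the coefficients together. We obtain holomorphic families of compact Riemann surfaces $\Sigma_j(\lambda)$ with functions $G_{j,\lambda}$, unchanged outside the disks.

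For large $n$, the $j$th piece of $\sigma_{-q_j}M_n$, with its Gauss map, is the compact part of $\Sigma_j(\lambda_n)$ bounded by $|w|=R$, where $\lambda_n\to0$. Indeed, outside the disks the Gauss map identifies that piece with the corresponding part of $\Sigma_j$. Each remaining disk is a branched cover of degree $e$. Completing it by the exterior part of $\xi\mapsto\xi^e$ yields a polynomial of the form $\Pi$. Its critical values tend to $0$, and therefore so do its coefficients.

Now let $q_1<\dots<q_m$ be any widely spaced real numbers. Remove the disks $|w-q_j|<R$ from the plane and glue in the compact parts of the $\Sigma_j(\lambda)$. The result is a punctured Riemann surface of genus $g$. It carries a meromorphic function $G$, equal to $e^{iw}$ on the planar part and to $e^{iq_j}G_{j,\lambda}$ on the $j$th piece. Set
\[
z_{jk}=\frac1{q_j-q_k}\qquad(j\ne k).
\]

\emph{Step 2: the height differential.} Choose $a$-cycles on each $\Sigma_j$, away from the disks and the end. Let $\psi$ be a bounded holomorphic function on $|w|<3R$, and let $x_j\in\CC^{g_j}$. There is a unique holomorphic form on the part of $\Sigma_j(\lambda)$ inside $|w|=3R$ that has $a$-periods $x_j$ and equals $(\psi+\varphi)\,dw$ on $R<|w|<3R$, where $\varphi$ is holomorphic on $|w|>R$ and is $O(w^{-2})$.

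This form is a combination of the normalized holomorphic differentials plus the integral, over $|w|=2R$, of a primitive of $\psi$ against the fundamental bidifferential of $\Sigma_j(\lambda)$. Those objects depend holomorphically on $\lambda$ \cite{Fay}. Hence
\[
\varphi=\mathcal T_j(\lambda)(\psi,x_j),
\]
where $\mathcal T_j(\lambda)$ is a bounded linear operator, holomorphic in $\lambda$, with values in the space of holomorphic functions on $|w|>3R$ for which $w^2\varphi$ is bounded.

These forms fit together into a form $dh$ on the glued surface, equal to $(1+\sum\varphi_k(w-q_k))\,dw$ on the planar part, precisely when
\begin{equation}\label{eq:match}
\psi_j(w)=1+\sum_{k\ne j}\varphi_k(w+1/z_{jk}),\qquad \varphi_j=\mathcal T_j(\lambda)(\psi_j,x_j).
\end{equation}
Between the spaces just described, the operator $\varphi\mapsto\varphi(\,\cdot+1/z)$ is holomorphic in $z$ near $0$, and its norm is $O(|z|^2)$. Regard the $z_{jk}$ as independent small complex variables. A Neumann series then shows that \eqref{eq:match} has a unique solution, and that the solution is holomorphic in $(\lambda,x,z)$, including at $z=0$.

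By uniqueness, the height differential of $M_n$ arises in this way, from parameters $(\lambda_n,x_n,z_n)$ converging to a point $(0,x^0,0)$.

\emph{Step 3: the equations.} The requirement that $G^{\pm1}dh$ be holomorphic amounts to the vanishing of finitely many contour integrals around the zeros and poles of the $G_j$. When it holds, $dh$ has no further zeros, since it has $2g$ zeros in all. The period conditions \eqref{eq:periods} need only be imposed on the cycles in the $m$ pieces.

None of these conditions changes when $G$ is multiplied by a constant of modulus one. So the factors $e^{iq_j}$ can be omitted, and we have finitely many real analytic equations in $(\lambda,x,z)$ near $(0,x^0,0)$.

Let $\mathcal Z$ be the set of solutions, in a small closed ball about that point, for which $z$ comes from real numbers $q_1<\dots<q_m$. The last condition is semialgebraic. So $\mathcal Z$ is a relatively compact semianalytic set. It therefore has finitely many components, and any two points in a component are joined by a piecewise analytic path \cite{BM}.

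Setting $q_1=0$, each point of $\mathcal Z$ determines a minimal immersion. For large $n$, one of these is $M_n$, up to a screw motion. Infinitely many of the $M_n$ therefore come from one component.

\emph{Step 4: embeddedness.} Consider a path in $\mathcal Z$. By lemma~\ref{lem:far}, the corresponding immersions are uniformly proper and are injective outside a fixed compact set. Hence embeddedness is an open condition along the path.

It is also a closed condition. Two distinct minimal disks that meet must cross. So in a limit of embeddings, any two local sheets that meet coincide, and the set of multiple points is open and closed. That set is empty because it contains no points far out in the end.

Thus a path in $\mathcal Z$ that starts at some $M_n$ consists of embedded surfaces.
\end{proof}

\section{Finiteness of families: theorem~\ref{thm1} for several ends}\label{sec:more-ends}

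By \cite{CM} and \cite{Co}, a complete embedded minimal surface with finite topology and at least two ends has finite total curvature. By \cite[Theorem 1.4]{MPR}, its number of ends is bounded in terms of its genus. So we may fix both the genus and the number of ends.

Such a surface is given by $\Re\int\omega$ on a compact Riemann surface $\Sigma$ minus finitely many points $p_i$. Here $\omega=(\omega_1,\omega_2,\omega_3)$ is a triple of meromorphic forms with no common zeros and with $\sum\omega_k^2=0$. The triple has a double pole at each $p_i$ and no other poles. Using a Hilbert scheme, we can find a family of data $(\Sigma,p_i,\omega)$ of this kind, parametrized by a complex algebraic variety $\mathcal A$, that contains every isomorphism class.

Let $\mathcal P$ be the variety of triples $(\alpha,x,y)$, where $\alpha\in\mathcal A$ and $x$ and $y$ are distinct points of the corresponding punctured surface. Stratify $\mathcal P$ into finitely many smooth varieties. On each stratum, $\omega_k$ is an algebraic section of the bundle with fibers $H^1(\Sigma\setminus\{p_i\},\{x,y\})$. The Gauss--Manin connection on this bundle has regular singularities and quasi-unipotent local monodromy \cite{De,Ka}.

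Compactify the stratum by a divisor with normal crossings, and cover it by finitely many products of closed disks and sectors. On each product, the periods $\oint\omega_k$ and a branch of $\int_x^y\omega_k$ are finite sums of terms
\[
F(z)\prod_iz_i^{b_i}(\log z_i)^{n_i},
\]
where $F$ is holomorphic near the closed polydisk, the $b_i$ are rational, and the $n_i$ are nonnegative integers. These functions are definable in the structure $\RR_{\mathrm{an},\exp}$, which is o-minimal \cite{DM}.

A point $\alpha\in\mathcal A$ defines a complete embedded minimal surface if and only if the real parts of the periods vanish and $\Re\int_x^y\omega\ne0$ for all $x\ne y$. Both conditions are first-order statements about finitely many definable functions. So the set of such $\alpha$ is definable, and it therefore has finitely many path components. A path in that set is a deformation. This completes the proof of theorem~\ref{thm1}. \qed

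\end{document}
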